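\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\x}{\times}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Homeo}{Homeo}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{add}{Addendum}
\newtheorem*{prop}{Proposition}
\newtheorem{Cla}{Claim}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Exotic Hyperbolic Manifolds which Admit\\ no Negatively Curved Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Lawson and Yau conjectured that closed negatively curved manifolds with isomorphic fundamental groups are diffeomorphic; see \cite{Y}. Farrell and Jones \cite{FJ1} disproved this using exotic spheres. Counterexamples which are not even PL homeomorphic were then found in dimension 6 by Ontaneda \cite{O}, and in all dimensions $\geq 6$ by Farrell, Jones and Ontaneda \cite{FJO} and by Farrell, Ontaneda and Raghunathan \cite{FOR}. The last of these constructions underlies the harmonic cellular maps of Farrell and Ontaneda \cite{FO}. In each case one changes the smooth structure of a real hyperbolic manifold and shows that negative curvature survives the change. This raises the question whether it always survives: must a closed smooth manifold which is homeomorphic to a real hyperbolic manifold admit a negatively curved metric?

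Several neighboring questions are known to have negative answers. Exotic tori admit no nonpositively curved metric, and indeed no metric without conjugate points \cite{BI}. Aravinda and Farrell \cite{AF} and Okun \cite{Ok} gave other smoothings of nonpositively curved manifolds on which nonpositive curvature is impossible. Farrell and Jones \cite{FJ3} found smoothings of noncompact hyperbolic manifolds of finite volume which carry no complete, finite volume metric of pinched negative curvature. All of these results depend on flats or cusps, and the fundamental groups contain $\Z^2$. There are also closed locally CAT(0) manifolds with no nonpositively curved Riemannian metric \cite{DJ}, \cite{DJL}, but there the obstruction is topological and applies to every smooth structure. As far as we know, no obstruction has been found for any smoothing of a closed negatively curved manifold.

In this paper we answer the question in the negative. We show that there is a closed smooth manifold, homeomorphic to a real hyperbolic manifold, on which every Riemannian metric has conjugate points. Thus the existence of a negatively curved metric on a closed manifold is not a topological property. This is Theorem \ref{T:1}. The examples have dimension 4 or 5, and our proof does not decide which. The Addendum to Theorem \ref{T:1} exhibits a 5-manifold with the following property: either it is an example, or a certain closed hyperbolic 4-manifold has an exotic smoothing which is one.

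We also prove a stable form of the Lawson--Yau conjecture in dimension 4. Homotopy equivalent closed negatively curved 4-manifolds become diffeomorphic after multiplication by a circle, and they are smoothly $s$-cobordant. This is Theorem \ref{T:2} and its Addendum. Both statements are false in every dimension $\geq 6$.

The two theorems follow from a Proposition about the Casson--Sullivan invariant, which is the first obstruction to smoothing a homeomorphism. The Proposition says, in two ways, that a metric without conjugate points pushes this invariant down one dimension. In dimension 5 we pass to the covering space $X\x\R$ belonging to a totally geodesic hypersurface $X$. A modified distance function has no critical points far out in this cover. Its level set $\X$ is a closed smooth 4-manifold, and the gradient flow defines a cell-like map from $\X$ to the copy of $X$ at infinity. By Quinn's approximation theorem \cite{Q1}, $\X$ is a smoothing of $X$, and it inherits the invariant. In dimension 4 we use instead the 3-spheres at infinity of the tangent spaces. Here Hatcher's proof of the Smale conjecture \cite{H} forces the invariant to vanish.

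The use of the sphere at infinity to compare tangent bundles goes back to Cheeger and Gromov, and to Farrell and Hsiang \cite{FH}. Ferry and Weinberger \cite{FW} showed that a homotopy equivalence to a closed nonpositively curved manifold is covered by an isomorphism of unstable topological tangent bundles. Our 4-dimensional argument follows this line of thought, keeping track of the linear structures. The Appendix proves a parametrized form of the approximation theorem for cell-like maps by a standard argument.

\section{Main results}

Closed manifolds are assumed to be connected. Cohomology has coefficients in $\Z_2$.

\begin{thm}\label{T:1}
There is a closed smooth manifold, of dimension $4$ or $5$, which is homeomorphic to a real hyperbolic manifold and on which every Riemannian metric has conjugate points. In particular, it admits no Riemannian metric of nonpositive sectional curvature.
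\end{thm}

\begin{add}
For every $r>0$ there are closed orientable real hyperbolic manifolds $M^5$ and $X^4$, with injectivity radii at least $r$, and a smooth manifold $\M$ homeomorphic to $M$, with the following properties. A $2$-sheeted cover of $\M$ is diffeomorphic to a real hyperbolic manifold, and at least one of {\rm(a)} and {\rm(b)} holds.
\begin{enumerate}[{\rm(a)}]
\item Every Riemannian metric on $\M$ has conjugate points.
\item There is a smooth manifold $\X$, homeomorphic to $X$, on which every Riemannian metric has conjugate points.
\end{enumerate}
\end{add}

\begin{rem}
Since $r$ is arbitrary, there are infinitely many examples. By Klingenberg's theorem \cite{K}, none of them has a Riemannian metric with Anosov geodesic flow.
\end{rem}

\begin{rem}
The manifold $\M$ is the 5-dimensional analogue of the manifolds used in \cite{FOR} and \cite{FO}, which do have metrics with sectional curvatures arbitrarily close to $-1$. In case (b), $\X$ is an exotic closed hyperbolic 4-manifold. We know of no such manifold, although exotic closed aspherical 4-manifolds exist \cite{DHHRS}. We do not know whether there are examples as in Theorem \ref{T:1} in dimensions $\geq6$.
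\end{rem}

\begin{thm}\label{T:2}
Let $f:N\to M$ be a homotopy equivalence of closed Riemannian $4$-manifolds, where $M$ is negatively curved and $N$ has no conjugate points. Then $f\x\id:N\x\bS^1\to M\x\bS^1$ is homotopic to a diffeomorphism.
\end{thm}

\begin{add}
The manifolds $N$ and $M$ of Theorem \ref{T:2} are smoothly $s$-cobordant. Hence they become diffeomorphic after taking the connected sum with sufficiently many copies of $\bS^2\x\bS^2$.
\end{add}

\begin{rem}
In dimensions $\geq5$, smoothly $s$-cobordant closed manifolds are diffeomorphic. So the examples of \cite{FJO} show that these conclusions fail in all dimensions $\geq 6$. We do not claim that $N$ and $M$ are themselves diffeomorphic, or homeomorphic.
\end{rem}

To state the Proposition we recall some smoothing theory from \cite[Essays IV and V]{KS}; see also \cite[\S2]{G}. Let $h:N\to M$ be a local homeomorphism between smooth manifolds without boundary. The map $h\x h$ induces an isomorphism from the tangent microbundle of $N$ to the pullback of that of $M$. We call it the \emph{topological differential} of $h$. Through it the tangent microbundle of $N$ has two vector bundle structures, $TN$ and $h^*TM$. Their stable difference lies in $[N,Top/O]$. Its image under $Top/O\to Top/PL\simeq K(\Z_2,3)$ is the \emph{Casson--Sullivan invariant}
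\[
\cs(h)\in H^3(N).
\]
It has the following properties, of which the first three hold in every dimension.
\begin{enumerate}[(S1)]
\item $\cs(h'\circ h)=\cs(h)+h^*\cs(h')$, and $\cs$ vanishes on local diffeomorphisms. In particular $\cs$ commutes with restriction to open sets and with passage to covering spaces.
\item $\cs(h\x\id_Z)=\pr_N^*\cs(h)$ for every smooth manifold $Z$ without boundary.
\item If the topological differential of $h$ is isotopic, through microbundle isomorphisms, to an isomorphism of vector bundles, then $\cs(h)=0$.
\item Let $M$ be a closed smooth 5-manifold. For each $\theta\in H^3(M)$ there are a smooth manifold $N$ and a homeomorphism $h:N\to M$ with $\cs(h)=h^*\theta$. A homeomorphism $h:N\to M$ with $\cs(h)=0$ is isotopic to a diffeomorphism.
\end{enumerate}
Property (S4) is the classification theorem of Kirby and Siebenmann, combined with the fact that $PL/O$ is 6-connected.

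Let $M=\bH^5/\Gamma$ be a closed real hyperbolic manifold. Suppose that $P\subset\bH^5$ is a hyperplane and that $\Pi\subset\Gamma$ is a subgroup which preserves $P$ and each of its two sides, and acts cocompactly on $P$. We call $X=P/\Pi$, with its natural immersion $\iota:X\to M$, a \emph{geodesic hypersurface} of $M$.

\begin{prop}
Let $N$ be a closed Riemannian manifold without conjugate points.
\begin{enumerate}[{\rm(i)}]
\item Let $M$ be a closed real hyperbolic $5$-manifold with a geodesic hypersurface $\iota:X\to M$. Let $h:N\to M$ be a homeomorphism, and write $\cs(h)=h^*\theta$. Then there are a closed smooth $4$-manifold $\X$ and a homeomorphism $e:\X\to X$ with $\cs(e)=e^*\iota^*\theta$.
\item Let $M$ be a closed negatively curved $4$-manifold and let $f:N\to M$ be a homotopy equivalence. Then every homeomorphism $h:N\x\bS^1\to M\x\bS^1$ homotopic to $f\x\id$ has $\cs(h)=0$.
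\end{enumerate}
\end{prop}

We now deduce the theorems from the Proposition.

\begin{proof}[Proof of Theorem \ref{T:1} and its Addendum]
It suffices to prove the Addendum. Lemma \ref{L:arith} below provides $M$, a geodesic hypersurface $\iota:X\to M$, and classes $\alpha\in H^1(M)$ and $\beta\in H^2(M)$ such that $\theta=\alpha\cup\beta$ satisfies $\iota^*\theta\neq0$. By (S4) there are a smooth manifold $\M$ and a homeomorphism $h:\M\to M$ with $\cs(h)=h^*\theta$.

The class $\theta$ pulls back to zero in the 2-sheeted cover of $M$ determined by $\alpha$. By (S1) and (S4), the corresponding lift of $h$ is isotopic to a diffeomorphism.

Suppose that (a) fails. Part (i) of the Proposition, with $N=\M$, gives a closed smooth manifold $\X$ and a homeomorphism $e:\X\to X$ with $\cs(e)\neq0$. By (S2), $\cs(e\x\id_{\bS^1})\neq0$. Part (ii), with $f=e$, now shows that $\X$ has no metric without conjugate points. Thus (b) holds.
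\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2} and its Addendum]
Farrell and Jones \cite{FJ2} proved that a homotopy equivalence from a closed manifold to a closed nonpositively curved manifold of dimension $\geq5$ is homotopic to a homeomorphism. So $f\x\id$ is homotopic to a homeomorphism $h$. By part (ii) of the Proposition and (S4), $h$ is isotopic to a diffeomorphism. This proves the theorem.

The diffeomorphism lifts to a diffeomorphism $N\x\R\to M\x\R$. For large $t$, the region between the image of $N\x\{0\}$ and $M\x\{t\}$ is a smooth $h$-cobordism. It is an $s$-cobordism because $Wh(\pi_1M)=0$; see \cite{FJ2}. The last assertion of the Addendum holds for any smoothly $s$-cobordant closed 4-manifolds \cite{Q2}.
\end{proof}

Section \ref{S:lemmas} contains three lemmas, and the Proposition is proved in Section \ref{S:proof}.

\section{Preliminary Lemmas}\label{S:lemmas}

The first lemma supplies the hyperbolic manifolds. It plays the role that \cite[Lemma 2.1]{FO} plays in dimensions $\geq6$.

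\begin{lem}\label{L:arith}
For every $r>0$ there are a closed real hyperbolic $5$-manifold $M$, a geodesic hypersurface $\iota:X\to M$, and classes $\alpha\in H^1(M)$ and $\beta\in H^2(M)$ such that:
\begin{enumerate}[{\rm(1)}]
\item $M$ and $X$ are orientable and have injectivity radii at least $r$.
\item $\iota^*(\alpha\cup\beta)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta$ be the group of matrices with entries in $\Z[\sqrt2]$ in the identity component of the orthogonal group of the form
\[
-\sqrt2\,x_0^2+x_1^2+\dots+x_5^2 .
\]
It is a cocompact arithmetic lattice of simplest type acting on $\bH^5$. Likewise the subgroup fixing the last basis vector acts cocompactly on $\bH^4=\{x_5=0\}$, and the subgroup fixing the last two basis vectors acts cocompactly on $\bH^3=\{x_4=x_5=0\}$. All three actions preserve orientation. By a theorem of Bergeron, Haglund and Wise \cite{BHW}, $\Delta$ has a finite index subgroup $\Delta_0$ such that every convex cocompact subgroup of $\Delta_0$ is a retract of a finite index subgroup of $\Delta_0$.

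The principal congruence subgroups $\Delta(2^k)$ are normal in $\Delta$ and have trivial intersection, and each $\Delta(2)/\Delta(2^k)$ is a finite 2-group. Only finitely many conjugacy classes of $\Delta$ contain an element which moves some point a distance less than $2r$. So for large $k$, every nontrivial element of $\Delta_1=\Delta_0\cap\Delta(2^k)$ moves every point at least $2r$.

Let $\Lambda\subset\Delta_1$ be the subgroup fixing the last two basis vectors. It is convex cocompact. Choose a finite index subgroup of $\Delta_0$ which retracts onto $\Lambda$, and let $\Gamma$ be its intersection with $\Delta_1$. Then $\Gamma$ also retracts onto $\Lambda$. Let $\Pi\subset\Gamma$ be the subgroup fixing the last basis vector, and put
\[
Y=\bH^3/\Lambda,\qquad X=\bH^4/\Pi,\qquad M=\bH^5/\Gamma .
\]
Then $X$ is a geodesic hypersurface of $M$, and (1) holds. Since these manifolds are aspherical, the retraction gives a map $q:M\to Y$ such that the composite $Y\to X\to M\to Y$ is homotopic to the identity.

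The group $\Lambda$ has a nontrivial finite 2-group as a quotient. Hence there is a nonzero $\alpha_0\in H^1(Y)$. By Poincar\'e duality there is a $\beta_0\in H^2(Y)$ with $\alpha_0\cup\beta_0\neq0$. The classes $\alpha=q^*\alpha_0$ and $\beta=q^*\beta_0$ satisfy (2), because $\iota^*(\alpha\cup\beta)$ pulls back to $\alpha_0\cup\beta_0$ on $Y$.
\end{proof}

For the second lemma, recall that a nonempty compact subset of a manifold, possibly with boundary, is \emph{cell-like} if it is null-homotopic in each of its neighborhoods. This property does not depend on the embedding \cite{L}. A map is cell-like if the inverse image of every point is cell-like. We use the following approximation theorem.
\begin{quote}
Every cell-like map $\bS^3\to\bS^3$, and every cell-like map between closed 4-manifolds, is a uniform limit of homeomorphisms.
\end{quote}
See Armentrout \cite{A} and Siebenmann \cite{S} for the first case, and Quinn \cite[Corollary 2.6.2]{Q1} for the second.

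\begin{lem}\label{L:approx}
Let $B$ be a closed smooth manifold, possibly a point. Let $Z$ and $Z'$ be fiber bundles over $B$ whose fibers are either both $\bS^3$ or both closed $4$-manifolds. Assume that the fiber of $Z'$ is a Riemannian manifold on which the structure group acts by isometries. Let $\varphi:Z\to Z'$ be a continuous map over $B$ which is cell-like on each fiber. Then there is a continuous family of homeomorphisms $\varphi^s:Z\to Z'$ over $B$, $s\in[0,\infty)$, which converges uniformly to $\varphi$ as $s\to\infty$.
\end{lem}

This lemma is proved in the Appendix.

The third lemma is geometric. If $N$ is a closed Riemannian manifold without conjugate points and $\tilde N$ is its universal cover, then $(x,v)\mapsto(x,\exp_xv)$ is a diffeomorphism $T\tilde N\to\tilde N\x\tilde N$. Consequently all geodesics in $\tilde N$ minimize length. The distance function $d$ is smooth off the diagonal, and its gradient in each variable has length 1.

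Let $M=\bH^5/\Gamma$, $X=P/\Pi$ and $h:N\to M$ be as in part (i) of the Proposition. Let $\pi:\bH^5\to P$ be the orthogonal projection and let $t:\bH^5\to\R$ be the signed distance from $P$. Then $(\pi,t)$ identifies $\bH^5/\Pi$ with $X\x\R$, and
\begin{equation}\label{E:proj}
\|d\pi\|=1/\cosh t .
\end{equation}
Use $h$ to identify $\pi_1N$ with $\Gamma$. Put $\hat N=\tilde N/\Pi$, and let $\tilde h:\tilde N\to\bH^5$ and $\hat h:\hat N\to X\x\R$ be the lifts of $h$.

\begin{lem}\label{L:end}
There are a compact smooth $4$-manifold $\X$ without boundary and a smooth embedding $j:\X\x[0,\infty)\to\hat N$ such that $\Phi=\hat h\circ j=(\Phi_1,\Phi_2)$ has the following properties:
\begin{enumerate}[{\rm(1)}]
\item The image of $\Phi$ contains $X\x[T,\infty)$ for some $T$.
\item $\Phi_2(x,s)\to\infty$, uniformly in $x$, as $s\to\infty$.
\item $\Phi_1(\cdot,s)$ converges uniformly to a continuous map $\varphi:\X\to X$ as $s\to\infty$.
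\end{enumerate}
\end{lem}

\begin{proof}
Choose smooth maps homotopic to $h$ and $h^{-1}$. They have $\Gamma$-equivariant lifts $a:\tilde N\to\bH^5$ and $b:\bH^5\to\tilde N$ at bounded distance from $\tilde h$ and $\tilde h^{-1}$. Both are quasi-isometries, both are $L$-Lipschitz for some $L$, and $a\circ b$ is at bounded distance from the identity. Define
\[
p=b\circ\pi\circ a,\qquad \rho(x)=d(x,p(x)),\qquad \tau=t\circ a .
\]
The map $p$ is $\Pi$-equivariant, so $\rho$ and $\tau$ descend to $\hat N$. The function $\tau$ differs by a bounded amount from the second component of $\hat h$, so it is proper on $\hat N$. The distance from $a(x)$ to $a(p(x))$ differs by a bounded amount from $|\tau(x)|$. Hence there is an $A\geq1$ with
\begin{equation}\label{E:compare}
A^{-1}|\tau|-A\ \leq\ \rho\ \leq\ A|\tau|+A .
\end{equation}
In particular $\rho$ is proper on $\hat N$.

Choose $T_0>A^2$ with $\cosh T_0\geq2L^2$. At points where $\tau\geq T_0$, the function $\rho$ is positive, and therefore smooth. At such points $\|dp\|\leq1/2$ by (\ref{E:proj}). Since both partial gradients of $d$ have length 1,
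\[
|\nabla\rho|\ \geq\ 1-\|dp\|\ \geq\ 1/2\qquad\text{where }\tau\geq T_0 .
\]
Choose $r_0>AT_0+A$ and put
\[
V=\{x\in\hat N:\ \tau(x)\geq T_0,\ \rho(x)\geq r_0\},\qquad \X=V\cap\rho^{-1}(r_0).
\]
By (\ref{E:compare}), the closed set $V$ misses $\tau^{-1}(T_0)$ and contains every point where $\tau$ is sufficiently large. Thus $V$ is a smooth manifold with boundary $\X$, and $\rho:V\to[r_0,\infty)$ is proper and has no critical points. The flow of $\nabla\rho/|\nabla\rho|^2$ gives a diffeomorphism $j:\X\x[0,\infty)\to V$ with
\[
\rho(j(x,s))=r_0+s,\qquad |\partial j/\partial s|\leq2 .
\]
Property (1) follows. So does (2), because $\tau(j(x,s))\geq s/A$ by (\ref{E:compare}).

The map $\pi\circ a$ descends to a map $\hat N\to X$. By (\ref{E:proj}), the image under it of the curve $s\mapsto j(x,s)$ has speed at most $2L/\cosh(s/A)$. This is integrable, so these images converge as $s\to\infty$, uniformly in $x$. Finally, if $R$ bounds the distance between $a$ and $\tilde h$, then $\pi\circ a$ and $\pi\circ\tilde h$ are within $R/\cosh(\tau-R)$ of each other where $\tau\geq R$. This proves (3).
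\end{proof}

\section{Proof of the Proposition}\label{S:proof}

\noindent{\bf Part (i).}
Take $\X$, $j$, $\Phi$ and $\varphi$ from Lemma \ref{L:end}. Reparametrize the second factors of both $\X\x[0,\infty)$ and $X\x\R$ by $\tanh$. Then $\Phi$ extends to a continuous map
\[
\Phi:\X\x[0,1]\to X\x(-1,1],\qquad \Phi(x,1)=(\varphi(x),1).
\]
It embeds $\X\x[0,1)$ in $X\x(-1,1)$. For $c$ close to 1, the set $\Phi(\X\x(0,1))$ contains $X\x(c,1)$.

\begin{Cla}
The map $\varphi:\X\to X$ is cell-like.
\end{Cla}

\begin{proof}
The image of $\Phi$ is compact and contains $X\x(c,1)$, so $\varphi$ is onto. Let $y\in X$ and $K=\varphi^{-1}(y)\x\{1\}=\Phi^{-1}(y,1)$. Consider the sets
\[
W=\Phi^{-1}\bigl(O\x(c,1]\bigr),
\]
where $O$ is a small open ball about $y$ and $c$ is close to 1. By compactness they form a neighborhood basis of $K$. Each $W$ is an open subset of $\X\x(0,1]$, hence a manifold with boundary. Its interior is mapped homeomorphically by $\Phi$ onto $O\x(c,1)$. A manifold is homotopy equivalent to its interior, so $W$ is contractible.
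\end{proof}

In particular $\X$ is connected. Apply Lemma \ref{L:approx} with $B$ a point, and reparametrize. We obtain a continuous family of homeomorphisms $\varphi^s:\X\to X$, $s\in(0,1)$, which converges uniformly to $\varphi$ as $s\to1$ and equals a fixed homeomorphism $e$ for $s\leq1/2$. Note that $e$ is homotopic to $\varphi$. Define a homeomorphism
\[
\Psi:\X\x(0,1)\to X\x(0,1),\qquad \Psi(x,s)=(\varphi^s(x),s).
\]
Restricting to $\X\x(0,1/2)$ and using (S1) and (S2), we find
\begin{equation}\label{E:psi}
\cs(\Psi)=\pr_{\X}^*\cs(e).
\end{equation}

Now define $\kappa:X\x(0,2)\to X\x(-1,2)$ by
\[
\kappa(y,s)=\begin{cases}\Phi(\Psi^{-1}(y,s))& s<1,\\ (y,s)& s\geq1.\end{cases}
\]
If $s<1$ and $y=\varphi^s(x)$, then
\[
d(\Phi_1(x,s),y)\ \leq\ d(\Phi_1(x,s),\varphi(x))+d(\varphi(x),\varphi^s(x)).
\]
As $s\to1$, the right side tends to 0 and $\Phi_2(x,s)$ tends to 1, uniformly in $x$. Hence $\kappa$ is continuous. It is also injective, so it is an open embedding by invariance of domain. It is the identity on $X\x(1,2)$, and the inclusion of this set in $X\x(0,2)$ is a homotopy equivalence. Therefore $\cs(\kappa)=0$.

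Let $\Phi^\circ$ be the restriction of $\Phi$ to $\X\x(0,1)$. We compute $\cs(\Phi^\circ)$ in two ways. Since $\Phi^\circ=\kappa\circ\Psi$, (S1) and (\ref{E:psi}) give
\[
\cs(\Phi^\circ)=\pr_{\X}^*\cs(e).
\]
On the other hand $\Phi^\circ$ is the composite of a smooth open embedding and the lift $\hat h$ of $h$. The class $\theta$ pulls back to $\pr_X^*\iota^*\theta$ on the covering space $X\x\R$. So (S1) gives
\[
\cs(\Phi^\circ)=(\pr_X\circ\Phi^\circ)^*\iota^*\theta=\pr_{\X}^*\,e^*\iota^*\theta ,
\]
because $\pr_X\circ\Phi^\circ$ is homotopic to $\varphi\circ\pr_{\X}$, and hence to $e\circ\pr_{\X}$. It follows that $\cs(e)=e^*\iota^*\theta$. This proves part (i).

\bigskip
\noindent{\bf Part (ii).}
We will show that the topological differential of $h$ is isotopic to a linear isomorphism. The assertion then follows from (S3).

Lift $f$ to a map $\tilde f:\tilde N\to\tilde M$ of universal covers. This is an equivariant quasi-isometry. Lifting a homotopy from $f\x\id$ to $h$, we obtain an equivariant homeomorphism
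\[
\tilde h=(h_1,h_2):\tilde N\x\R\to\tilde M\x\R
\]
at bounded distance from $\tilde f\x\id$. Put $B=N\x\bS^1$. Let $E=\pr_N^*TN$ and $E'=(\pr_M\circ h)^*TM$. These are Euclidean vector bundles of rank 4 over $B$, and
\[
TB=E\oplus\R,\qquad h^*T(M\x\bS^1)=E'\oplus\R .
\]
Given $z\in B$, choose a lift $(x,t)\in\tilde N\x\R$ and put $y=h_1(x,t)$. Then $E_z=T_x\tilde N$ and $E'_z=T_y\tilde M$. For $v\in E_z$ and $u\in\R$, define
\begin{align*}
F_z(v)&=\exp_y^{-1}\tilde f(\exp_xv),\\
H_z(v,u)&=\bigl(\exp_y^{-1}h_1(\exp_xv,t+u),\ h_2(\exp_xv,t+u)-h_2(x,t)\bigr).
\end{align*}
By equivariance these do not depend on the lift. The exponential maps are diffeomorphisms, so $H:E\oplus\R\to E'\oplus\R$ is a homeomorphism over $B$. It preserves the zero section and represents the topological differential of $h$. Since $M$ is negatively curved, $\exp_y^{-1}$ is 1-Lipschitz. Hence
\begin{equation}\label{E:HF}
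|H_z(v,u)-(F_z(v),u)|\quad\text{is bounded.}
\end{equation}
Here and below, all bounds and limits are uniform in $z$, $v$ and $u$.

Let $v\in E_z$ be a unit vector. Geodesics in $\tilde N$ minimize length, so $c(r)=\tilde f(\exp_xrv)$, $r\geq0$, is a quasi-geodesic ray with uniform constants. It starts within bounded distance of $y$. By the stability of quasi-geodesics \cite[III.H.1.7 and III.H.3.1]{BH}, it stays within bounded distance of a unique geodesic ray from $y$. Let $\varphi_z(v)\in E'_z$ be the initial unit vector of that ray, and put
\[
\ell(r)=\ell(z,v,r)=|F_z(rv)|=d(y,c(r)).
\]
There is an $A\geq1$ such that $\ell(0)\leq A$ and, for $0\leq r\leq r'$,
\begin{gather}
|F_z(rv)-\ell(r)\varphi_z(v)|\leq A,\label{E:ray}\\
A^{-1}(r'-r)-A\ \leq\ \ell(r')-\ell(r)\ \leq\ A(r'-r)+A.\label{E:ell}
\end{gather}
Inequality (\ref{E:ray}) holds because $\exp_y^{-1}$ is 1-Lipschitz. For (\ref{E:ell}), note that $c(r)$ lies within bounded distance of the geodesic segment from $y$ to $c(r')$. So $\ell(r')-\ell(r)$ differs from $d(c(r),c(r'))$ by a bounded amount.

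It follows that $F_z(rv)/|F_z(rv)|$ converges uniformly to $\varphi_z(v)$ as $r\to\infty$. Thus $\varphi:S(E)\to S(E')$ is a continuous map of unit sphere bundles.

\begin{Cla}
Each map $\varphi_z:S(E_z)\to S(E'_z)$ is cell-like.
\end{Cla}

\begin{proof}
Compactify $E_z$ and $E'_z$ radially to closed balls $D$ and $D'$. Identify the interiors of these balls with $\tilde N$ and $\tilde M$ by the exponential maps. Then $\tilde f$ and $\varphi_z$ together form a continuous map $\bar F:D\to D'$.

A homotopy inverse of $f$ has a lift $\tilde g$ such that $\tilde g\tilde f$ is equivariantly homotopic to the identity. By cocompactness there is an $R$ such that $\tilde f\tilde g$ moves each point at most $R$, and the image under $\tilde f$ of each track of this homotopy has diameter at most $R$.

Let $\xi\in\partial D'$ and $K=\varphi_z^{-1}(\xi)=\bar F^{-1}(\xi)$. If $m_i\in\tilde M$ tends to $\xi$, then so does $\tilde f\tilde g(m_i)$. Since $D$ is compact, $K$ is nonempty. The sets $\bar F^{-1}(U)$, for $U$ an open neighborhood of $\xi$, form a neighborhood basis of $K$.

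Given $U$, choose an open neighborhood $U'\subset U$ of $\xi$ such that $U'\cap\tilde M$ is contractible and its closed $R$-neighborhood in $\tilde M$ lies in $U$. A narrow cone about $\xi$, truncated far from the origin, will do. The manifold $\bar F^{-1}(U')$ deforms into its interior $W=\tilde f^{-1}(U'\cap\tilde M)$. By the choice of $R$, the inclusion of $W$ in $\bar F^{-1}(U)$ is homotopic to the composite
\[
W\ \xrightarrow{\ \tilde f\ }\ U'\cap\tilde M\ \xrightarrow{\ \tilde g\ }\ \bar F^{-1}(U).
\]
The middle space is contractible. Hence $K$ is null-homotopic in $\bar F^{-1}(U)$.
\end{proof}

Lemma \ref{L:approx} now gives a continuous family of homeomorphisms $\varphi^s:S(E)\to S(E')$ over $B$ such that
\[
\epsilon(s)=\sup_{z,v}|\varphi^s_z(v)-\varphi_z(v)|\to0\qquad\text{as }s\to\infty .
\]
The next step is special to our dimension. The inclusion $O(4)\to\Homeo(\bS^3)$ is a weak homotopy equivalence, by the theorems of Hatcher \cite{H} and Cerf \cite{C}. Regard $\varphi^0$ as a section of the bundle over $B$ whose fiber at $z$ is the space of homeomorphisms $S(E_z)\to S(E'_z)$. By obstruction theory it is homotopic to a section of the subbundle of linear isometries. Inserting this homotopy at the start of the family, we may assume that $\varphi^0$ is the restriction of a vector bundle isometry $J:E\to E'$.

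We next replace $\ell$ by an increasing function. Put $T=2A^2$ and
\[
\lambda(r)=\lambda(z,v,r)=\frac1T\int_0^T\bigl(\ell(r+\sigma)-\ell(\sigma)\bigr)\,d\sigma .
\]
This is continuous in $(z,v,r)$, and $\lambda(0)=0$. By (\ref{E:ell}), $|\lambda-\ell|$ is bounded and
\[
\lambda'(r)=\frac{\ell(r+T)-\ell(r)}{T}\ \geq\ \frac1{2A}.
\]
For unit vectors $v$ and $r,s\geq0$, define homeomorphisms over $B$ by
\[
C_1:E\to E,\quad C_1(rv)=\lambda(z,v,r)\,v;\qquad
C_2:E\to E',\quad C_2(sv)=s\,\varphi_z^s(v).
\]
Linear interpolation between $\lambda(r)$ and $r$ is an isotopy from $C_1$ to the identity. The maps $sv\mapsto s\,\varphi_z^{\sigma s}(v)$, $\sigma\in[0,1]$, form an isotopy from $J$ to $C_2$. Therefore $C=C_2\circ C_1$ is isotopic to $J$ by an isotopy over $B$ which preserves the zero section.

By (\ref{E:ray}),
\[
|F_z(rv)-C(rv)|\ \leq\ A+|\ell(r)-\lambda(r)|+\lambda(r)\,\epsilon(\lambda(r)),
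\]
and $|C(rv)|=\lambda(r)$. Combine this with (\ref{E:HF}). The homeomorphism $G=H\circ(C\x\id)^{-1}$ of $E'\oplus\R$ then satisfies
\[
|G(w,u)-(w,u)|\ \leq\ A'+|w|\,\epsilon(|w|)
\]
for some constant $A'$. We finish with an Alexander isotopy. For $0<\sigma\leq1$ put $G_\sigma(w,u)=\sigma\,G(w/\sigma,u/\sigma)$. Then
\[
|G_\sigma(w,u)-(w,u)|\ \leq\ \sigma A'+|w|\,\epsilon(|w|/\sigma).
\]
Since $\epsilon$ is bounded and tends to 0 at infinity, the right side tends to 0 as $\sigma\to0$, uniformly on compact sets. Setting $G_0=\id$, we get an isotopy over $B$ from the identity to $G$ which preserves the zero section.

Thus $H=G\circ(C\x\id)$ is isotopic, through microbundle isomorphisms, to $C\x\id$ and hence to the linear isomorphism $J\x\id$. By (S3), $\cs(h)=0$. This completes the proof of the Proposition.\qed

\section*{Appendix}

We prove Lemma \ref{L:approx}. Let $Q$ be the fiber of $Z'$, and give $\Homeo(Q)$ the supremum metric. This metric is invariant under right translations, and $\Homeo(Q)$ is locally contractible by the theorem of \v{C}ernavski\u{\i} and Edwards--Kirby \cite{EK}. Hence:
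\begin{enumerate}
\item[$(*)$] For each $\eta>0$ there is an $\eta'>0$ such that every map from a sphere to $\Homeo(Q)$, with image of diameter at most $\eta'$, extends to a map of the disc with image of diameter at most $\eta$.
\end{enumerate}

For $b\in B$, let $\cH_b$ be the space of homeomorphisms $Z_b\to Z'_b$, with the supremum metric. By the approximation theorem quoted in Section \ref{S:lemmas}, $\varphi_b$ is a uniform limit of elements of $\cH_b$. In particular $\cH_b$ is nonempty, and so it is isometric to $\Homeo(Q)$. The spaces $\cH_b$ form a bundle $\cH$ over $B$, whose sections are the homeomorphisms $Z\to Z'$ over $B$. Local trivializations of $Z$, together with isometric local trivializations of $Z'$, preserve the supremum distances between maps $Z_b\to Z'_b$. We pull $\cH$ and $\varphi$ back to $B\x[0,1]$ without changing notation.

\begin{Cla}
For each $\eta>0$ there is a $\delta(\eta)>0$ with the following property. Let $L$ be either $B\x\{0,1\}$ or the empty set. Then every section of $\cH$ over $L$ which is within $\delta(\eta)$ of $\varphi$ extends to a section over $B\x[0,1]$ which is within $\eta$ of $\varphi$.
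\end{Cla}

\begin{proof}
Let $n=\dim B+1$ and $\eta_n=\eta$. Using $(*)$, choose successively $\eta_{n-1},\dots,\eta_0>0$ so that $\eta_{i-1}\leq\eta_i/4$ and spheres of diameter at most $3\eta_{i-1}$ bound discs of diameter at most $\eta_i/2$. Put $\delta(\eta)=\eta_0$.

Triangulate $B\x[0,1]$, with $L$ a subcomplex, so finely that over each simplex the bundles have trivializations in which $\varphi_b$ varies by at most $\eta_0$. At each vertex outside $L$, choose a homeomorphism within $\eta_0$ of $\varphi_b$. Suppose that the section has been defined over $L$ and the $(i-1)$-skeleton, and is within $\eta_{i-1}$ of $\varphi$. Consider an $i$-simplex not in $L$. In its trivialization, the values of the section on the boundary form a set of diameter at most $2\eta_{i-1}+\eta_0\leq3\eta_{i-1}$. Extend the section over the simplex with image of diameter at most $\eta_i/2$. The extension is within $\eta_i/2+\eta_{i-1}+\eta_0\leq\eta_i$ of $\varphi$. The claim follows by induction.
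\end{proof}

The case $L=\emptyset$ shows that $\cH$ has sections over $B$ arbitrarily close to $\varphi$. For each integer $k\geq0$, choose a section $\varphi^k$ whose distance from $\varphi$ is less than both $\delta(2^{-k})$ and $\delta(2^{1-k})$. The case $L=B\x\{0,1\}$ joins $\varphi^k$ to $\varphi^{k+1}$ by sections $\varphi^s$, $k\leq s\leq k+1$, which are within $2^{-k}$ of $\varphi$. This proves Lemma \ref{L:approx}.

\end{document}
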